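# Stein splicing and the Neumann–Wahl conjectures on surface singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Neumann and Wahl conjectured that the Milnor fiber of a splice type singularity with integral homology sphere link is assembled from two simpler Milnor fibers by a four-dimensional splicing operation. We lift this operation to Stein surfaces and prove the conjecture up to Stein deformation for all splice type singularities, with no hypothesis on the link.

Stein splicing does not need the semigroup condition. We deduce that, for every normal surface singularity with rational homology sphere link, the contact link of the universal abelian cover has a simply connected Stein filling with $c_1=0$. For an integral homology sphere, the signature of this filling is eight times the Casson invariant.

## 1. Introduction

The *link* of a normal complex surface singularity is its intersection with a small sphere. Its complex tangencies form the *canonical contact structure*, whose contactomorphism type depends only on the oriented link [CNP]. For a complete intersection, this contact manifold has a distinguished Stein filling, the *Milnor fiber*. That filling is simply connected and has $c_1=0$.

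Links that are integral homology spheres are built from Seifert fibered ones by *splicing*, as recorded by a *splice diagram* [EN]. When a diagram satisfies the arithmetic *semigroup condition*, Neumann and Wahl attach to it complete intersections of *splice type* [NW3, NW4]. Three conjectures guided their work.

- The Milnor fiber of a complete intersection with integral homology sphere link $\Sigma$ has signature $8\lambda(\Sigma)$, where $\lambda$ is the Casson invariant [NW1]. Némethi and Okuma proved this for splice type singularities [NO].
- The universal abelian cover of a $\mathbb Q$-Gorenstein singularity with rational homology sphere link is a complete intersection [NW2]. This was disproved in [LMN].
- The *Milnor fiber conjecture* [NW4, §6] concerns a splice type singularity with integral homology sphere link and an internal edge of its diagram. It predicts that the Milnor fiber is homeomorphic to
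$$F_1^\circ\ \cup_{G_1\times S^1}\ (G_1\times G_2)\ \cup_{S^1\times G_2}\ F_2^\circ .\tag{1.1}$$
Here $F_1,F_2$ are the Milnor fibers for the two sides of the edge, $G_k\subset F_k$ is a pushed-in fiber surface of the splicing knot, and $F_k^\circ$ is its exterior.

The last conjecture was checked for suspensions in [NW4]. Cueto, Popescu-Pampu and Stepanov outlined a general proof by logarithmic geometry in [CPS2], building on their tropical study [CPS1], and deferred the technical details to later work.

We define a splicing operation on Stein surfaces that refines (1.1) and allows links with several components in place of knots. Our first main result, stated precisely as Theorem 5.1, is the following.

**Theorem 1.1.** *Let $X$ be any splice type singularity and let $e$ be an internal edge of its diagram. The Milnor fiber of $X$ is Stein deformation equivalent to the Stein splice of the Milnor fibers of the splice type singularities on the two sides of $e$.*

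This contains the Milnor fiber conjecture. It also determines the symplectic structure, and it covers non-coprime diagrams, for which several singularities may appear on each side.

Our second main result leaves the range of splice type equations. The conjecture on universal abelian covers is false, but the filling that it predicts always exists.

**Theorem 1.2.** *Let $X$ be a normal surface singularity whose link $\Sigma$ is a rational homology sphere.*

1. *The link of the universal abelian cover of $X$, with its canonical contact structure, has a simply connected Stein filling $V$ with $c_1(V)=0$.*
2. *If $\Sigma$ is an integral homology sphere, then $V$ can be chosen with $\operatorname{sign}(V)=8\lambda(\Sigma)$.*

The filling is assembled from Milnor fibers of Brieskorn complete intersections, by the same recursion that Milnor fibers of splice type singularities obey (Corollary 5.4). We do not claim that it is always a Milnor fiber, or that its Stein structure is independent of all choices.

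**Corollary 1.3.** *The canonical contact structure on an integral homology sphere link has a unique Stein filling up to homeomorphism only for $S^3$ and the Poincaré sphere.*

The smoothing used for Theorem 1.1 is the edge deformation of [CPS2]. The side singularities and the central product of curves also appear there. Instead of rounding logarithmic spaces, we rescale the equations and compare plurisubharmonic functions. The convexity arguments adapt Thurston's trick, in the almost Stein form used for Lefschetz fibrations in [LVW]. A related gluing of Weinstein domains along pages is due to Avdek [A]. The decomposition of abelian covers used for Theorem 1.2 is Pedersen's [P].

Section 2 recalls splice type systems and cuts them along an edge. Section 3 puts Stein structures on domains with two partial fibrations, and Section 4 defines Stein splicing. Theorem 1.1 is proved in Section 5. Section 6 proves Theorem 1.2 and its corollary.

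## 2. Splice type systems and their two sides

In this section we fix notation, following [NW3, CPS1]. We then construct the side singularities and prove a non-degeneracy lemma.

### 2.1. Splice type systems

A *splice diagram* $\Gamma$ is a finite tree without vertices of valency two and with at least one *node* (internal vertex). It carries a positive integer $d_{v,e}$ for each node $v$ and each edge $e$ at $v$.

Let $\ell_{u,v}$ be the product of the weights adjacent to the path $[u,v]$ but not on it, and put $\ell_{v,v}=d_v=\prod_e d_{v,e}$. For a leaf $\lambda$, let $\ell'_{v,\lambda}$ be the product $\ell_{v,\lambda}$ with the weights at $v$ omitted. Each of the $n$ leaves has a variable $z_\lambda$, and each node has a weight vector $w_v=(\ell_{v,\lambda})_\lambda$.

We impose two conditions. The *edge determinant condition* asks that $d_{u,e}d_{v,e}>\ell_{u,v}$ for each edge $e$ joining two nodes $u,v$. The *semigroup condition* asks that for each pair $(v,e)$ there be a monomial $M_{v,e}$ of $w_v$-weight $d_v$ in the variables beyond $e$. Such a monomial is called *admissible*.

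A *splice type system* has, for each node $v$ of valency $n_v$, convergent series
$$f_{v,i}=\sum_e c_{v,e,i}M_{v,e}+g_{v,i},\qquad 1\le i\le n_v-2 .$$
All maximal minors of $(c_{v,e,i})_{e,i}$ must be non-zero (the *Hamm condition*). Every monomial of $g_{v,i}$ must have $w_u$-weight greater than $\ell_{u,v}$, for every node $u$.

We use three facts from [NW3, Theorems 2.6 and 3.1, Lemma 3.2]; see also [CPS1, §2].

**(S1)** The system defines an isolated complete intersection surface singularity.

**(S2)** Each monomial of $f_{v,i}$ has $w_u$-weight at least $\ell_{u,v}$. Equality holds exactly for the $M_{v,e}$ with $e$ not pointing towards $u$.

**(S3)** Let $e$ join $v$ to another node. For the nodes $u$ beyond $e$, keep only the admissible terms of $f_{u,i}$ that do not point towards $v$. These polynomials define the *end-curve* of $(v,e)$, in the variables beyond $e$. Away from $0$, their Jacobian has maximal rank along the curve, and the curve lies in the torus. There it consists of $r=\gcd_\lambda \ell'_{v,\lambda}$ orbits of $\mathbb C^*$, acting with weights $\ell'_{v,\lambda}/r$.

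### 2.2. Cutting along an edge

Fix a splice type singularity $X$ and an edge $e$ joining nodes $v_1,v_2$. Write $z=(x,y)$ for the variables on sides 1 and 2. Write $\Phi$ and $\Psi$ for the equations at the nodes of these sides.

Let $Z_1=\{\varphi(x)=0\}$ and $Z_2=\{\psi(y)=0\}$ be the two end-curves. They have $r_1$ and $r_2$ branches, and primitive weight vectors $\alpha$ and $\beta$. Choose Laurent monomials $s(x)$ and $t(y)$ of weight one. They parametrize the branches, which we write as $x=\xi_i(s)$ and $y=\zeta_j(t)$. The *side singularities* are
$$X_{1,j}=\{(x,t):\Phi(x,\zeta_j(t))=0\},\qquad X_{2,i}=\{(s,y):\Psi(\xi_i(s),y)=0\}.$$

**Proposition 2.1.** *Each $X_{1,j}$ is of splice type. Its diagram $\Gamma_1$ is obtained from side 1 by turning $v_2$ into a leaf $*$ and dividing by $r_2$ every weight that points towards $*$. The symmetric statement holds for $X_{2,i}$.*

*Proof.* We first check that these weights are divisible by $r_2$, by induction on the distance to $e$. By the semigroup condition, the weight at $v$ pointing towards $e$ is a sum of numbers $\ell'_{v,\lambda}$, with $\lambda$ in that direction. If $\lambda$ is on side 2, then $\ell'_{v,\lambda}$ is a multiple of $\ell'_{v_1,\lambda}=r_2\beta_\lambda$. Otherwise it has as a factor the weight pointing towards $e$ at a node closer to $e$.

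A path inside side 1 is adjacent to exactly one weight pointing towards $*$. So its linking number is divided by $r_2$, and so are the edge determinants. For a leaf $\mu$ on side 2 we have $\beta_\mu\ell^{\Gamma_1}_{v,*}=\ell_{v,\mu}/r_2$.

Hence, for each node $v$ on side 1, the substitution $y=\zeta_j(t)$ divides the $w_v$-weight of every monomial by $r_2$. Admissible monomials become non-zero multiples of admissible monomials, and the inequalities on the other monomials persist. ∎

For a coprime diagram, $r_1=r_2=1$ and $\Gamma_1,\Gamma_2$ are the two halves of $\Gamma$.

### 2.3. Non-degeneracy along arcs

The next lemma is a variant of the Newton non-degeneracy theorem of [CPS1]. The arc is not required to lie on $X$, which will let us perturb the equations.

**Lemma 2.2.** *Let $f=(f_{v,i})$ be a splice type system and let $z(\epsilon)$ be a non-constant analytic arc with $z(0)=0$. There is a weight vector $\omega$, a positive combination of at most two of the $w_v$, such that all limits $z^0_\lambda=\lim_{\epsilon\to0^+}\epsilon^{-\omega_\lambda}z_\lambda(\epsilon)$ exist and the following holds. If $\operatorname{in}_\omega f(z^0)=0$, then the matrix*
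$$\big(z_\lambda\partial_\lambda \operatorname{in}_\omega f_{v,i}\big)(z^0)$$
*has rank $n-2$, even after any one column is deleted.*

*Proof.* Let $o_\lambda\in(0,\infty]$ be the order of $z_\lambda$. Let $L(\omega)$ be the set of leaves at which $o_\lambda/\omega_\lambda$ is largest. We claim that one of two cases occurs for some $\omega$.

(a) $\omega=w_v$, and $L(\omega)$ either meets two branches of $\Gamma$ at $v$ or is a single leaf adjacent to $v$.

(b) $\omega$ lies strictly between $w_v$ and $w_{v'}$ for adjacent nodes $v,v'$, and $L(\omega)$ meets both sides of $[v,v']$.

Indeed, if (a) never occurs, then each node $v$ points to a neighboring node, in the direction of $L(w_v)$. Two adjacent nodes must point to each other. All $o_\lambda$ are then finite, since otherwise $L$ would be constant. Continuity gives (b).

Rescale $\omega$ so that $\min o_\lambda/\omega_\lambda=1$. Then $z^0$ exists and is non-zero. If some coordinate of $z^0$ vanishes, so do all those indexed by $L(\omega)$.

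Assume that $\operatorname{in}_\omega f(z^0)=0$. By (S2) and (S3), the coordinates of $z^0$ in a given branch, or side, are all zero or all non-zero. In case (b), it follows that $z^0$ lies in the torus, and (S3) gives rank $n-2$.

In case (a), suppose that two branches vanish. The Hamm condition then forces all $M_{v,e}(z^0)$ to vanish, so $z^0=0$, which is false. Thus at most one coordinate vanishes, and it belongs to a leaf adjacent to $v$.

By (S3), a vector is killed by the rows of the nodes other than $v$ exactly when it equals a multiple $\kappa_ew_v$ on each branch $e$. The rows of $v$ then read
$$\sum_e c_{v,e,i}\,M_{v,e}(z^0)\,\kappa_e=0 .$$
By the Hamm condition these equations are independent. So the kernel has dimension two.

In both cases, Euler's identity is a relation among the columns whose coefficients $\omega_\lambda$ are all non-zero. Any one column is therefore redundant. ∎

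## 3. Bifibered domains and their Stein structures

In this section we show that two partial fibrations around a convex core determine a Stein structure.

For a function $\rho$ on an almost complex manifold $(W,J)$, put $L_\rho(v)=-d(d\rho\circ J)(v,Jv)$. The function is *$J$-convex* if $L_\rho$ is positive definite. The form $L_\rho$ is natural under $J$-holomorphic maps, and
$$L_{\chi\circ\rho}(v)=\chi'(\rho)L_\rho(v)+\chi''(\rho)\big(d\rho(v)^2+d\rho(Jv)^2\big).\tag{3.1}$$

Let $W$ be a compact 4-manifold. A *Stein pair* on $W$ is a pair $(J,\rho)$ such that $\partial W$ is the regular maximal level of $\rho$, and $L_\rho(v)>0$ whenever $v\ne0$ and $d\rho(v)=d\rho(Jv)=0$.

By (3.1), $e^{K\rho}$ is then $J$-convex for large $K$. It defines a Weinstein structure up to homotopy [LVW, §1], hence a Stein structure up to deformation [CE, Theorem 1.1]. The boundary contact structure is $T\partial W\cap JT\partial W$. A path of Stein pairs gives deformation equivalent Stein domains.

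**Definition 3.1.** A *bifibered domain* is a compact space $W=C\cup R\cup S$, the union of three closed sets with disjoint interiors, with the following data:

- a finite set $\Lambda$ disjoint from $C$, $R\cap S$ and $\partial W$, outside which $W$ is an oriented 4-manifold with corners;
- maps $t$ and $s$ to $\mathbb C^*$, defined near $R$ and near $S$ respectively;
- increasing affine functions $b$ of $\log|t|$ and $a$ of $\log|s|$.

We require four properties.

1. Near $\Lambda$, the space $W$ is a normal complex surface and $t$, or $s$, is holomorphic. Elsewhere these maps are submersions. Every irreducible component of a fiber of $t|_R$ or $s|_S$ has non-empty boundary.
2. Near $R\smallsetminus S$, the sets $R$, $C$ and $\partial W$ are given by $0\le b\le1$, $b\le0$ and $b=1$. The symmetric statement holds near $S\smallsetminus R$.
3. Near each component of $R\cap S$, the map $(s,t)$ is an oriented chart onto a neighborhood of $\{0\le a=b\le1\}$ in $\{a,b\le1\}$. In it, $C=\{a,b\le0\}$, $R=\{b\ge\max(a,0)\}$ and $S=\{a\ge\max(b,0)\}$.
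4. The *core* $C$ is disjoint from $\partial W$. It has an almost complex structure $J$ that induces the orientation, makes $s$ and $t$ holomorphic, and admits a $J$-convex function.

A *deformation* is a smooth family of such data on smooth manifolds. Points of $\Lambda$ may merge, provided that the complex structures near them vary smoothly. When $\Lambda=\emptyset$, we call $R\cup S$, with the germs of $s$ and $t$ along it, a *collar*.

**Proposition 3.2.** *Let $W$ be a bifibered domain.*

1. *With its corners rounded, $W$ carries a Stein pair $(J,\rho)$. Near $\Lambda$, $J$ is the given structure and $\rho$ is strictly plurisubharmonic in a local embedding.*
2. *If $W$ is smooth, the resulting Stein deformation class depends only on the deformation class of $W$.*
3. *The same construction gives a contact structure on the outer boundary of any collar. Up to contactomorphism, it depends only on the deformation class of this boundary together with the fibrations $\arg t$ and $\arg s$ of its two parts.*

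*Proof.* **Step 1: the almost complex structure.** Call $J$ *admissible* if it induces the orientation, extends the given structures on $C$ and near $\Lambda$, and makes $t$ and $s$ holomorphic near $R$ and $S$.

Near $R\cap S$ this determines $J$. At any other point of $R\smallsetminus(C\cup\Lambda)$, the choice consists of a positive complex structure on $\ker dt$ and an off-diagonal term lying in a vector space. These choices form a contractible manifold, and the same holds on $S$. So admissible structures exist. They also exist along any deformation, with prescribed values at its two ends.

**Step 2: a weakly convex function.** Fix a small $\eta>0$. Take a smooth convex function $m$ with $m(x)=|x|$ for $|x|\ge\eta$ and $m''>0$ for $|x|<\eta$. In the charts of Definition 3.1(3) put
$$M=\tfrac12\big(a+b+m(a-b)\big).$$
Extend $M$ by $b$ near the rest of $R$ and by $a$ near the rest of $S$. We call $\{|a-b|<\eta\}$ the *neck*.

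Choose $0<\theta<1$ with $M<\theta$ on $\Lambda$. Take a smooth $\chi$ that vanishes on $(-\infty,0]$, has $\chi',\chi''>0$ on $(0,\infty)$, and satisfies $\chi(\theta)=1$. Put $h=\chi(M)$, extended by zero over $C$.

Since $L_a=L_b=0$, formula (3.1) gives $L_h\ge0$. It also shows that a non-zero vector $v$ with $L_h(v)=0$ is of one of three kinds:

- it is based in $C$;
- it lies in $\ker dt$, over $R$ minus the neck;
- it lies in $\ker ds$, over $S$ minus the neck.

**Step 3: an auxiliary function.** We construct $g$ with $L_g>0$ on all these vectors. Start with a function $g_0$ that is $J$-convex near $C$ and equals $|z|^2$ near each point of $\Lambda$, in a local embedding.

Consider a fiber of $t|_R$. Its normalization is a bordered Riemann surface without closed components. So it carries a strictly subharmonic function $q$, and a holomorphic function $p$ vanishing exactly over $\Lambda$. For small $\epsilon'>0$, the function $k=\chi(e^q|p|^2-\epsilon')$ is subharmonic and vanishes near $\Lambda$. It is strictly subharmonic outside a small neighborhood of $\Lambda$.

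Extend $k$ to $R$, keeping it zero near $\Lambda$. For large $K$, the Levi form of $g_0+Kk$ is positive on $\ker dt$ along this fiber, hence along nearby fibers. Near $b=0$, the function $g_0$ itself has this property.

Patch these functions with a partition of unity in the variable $t$. Such a partition contributes nothing to the Levi form on $\ker dt$. We obtain $g_R$, equal to $g_0$ near $b=0$ and near $\Lambda$, with $L_{g_R}>0$ on $\ker dt$. Construct $g_S$ in the same way. Finally, cut off $g_R-g_0$ and $g_S-g_0$ inside the neck and add them to $g_0$. This gives $g$.

**Step 4: conclusion.** By compactness, $\rho=h+\epsilon g$ is $J$-convex for all small $\epsilon>0$, and $1$ is a regular value. The domain $\{\rho\le1\}$ is $W$ with rounded corners. This proves (1).

The condition on $g$ is convex, and it is open in the parameters of a family. So $g$ can be chosen along any path of the other data, with prescribed ends. The choices of $\eta,m,\theta,\chi$ form a connected set. Together with Step 1, this proves (2).

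For (3), we only need the construction near $\{h=1\}$, where the core plays no role. By Gray's theorem, the contact structure is invariant under deformations of the collar. Lift $\partial_b$ to $R$ and $\partial_a$ to $S$, using $\partial_a+\partial_b$ in the charts. The flow identifies the collar with the product of its outer boundary and an interval. Besides $\arg t$ and $\arg s$, the remaining data are the affine functions $a,b$ and fiberwise collar coordinates at the corner. These form a connected space. ∎

## 4. Stein splicing

We now splice fibrations over discs. Singular total spaces are allowed, because they are needed in Section 6.

**Definition 4.1.** A *fibration* is a map $t\colon P\to D$ from a compact space onto a closed disc, with the following properties.

- Near a finite interior set $\Lambda$, $P$ is a normal complex surface and $t$ is holomorphic.
- Elsewhere, $P$ is an oriented 4-manifold with corners and $t$ is a submersion.
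- $\partial P$ is the union of $t^{-1}(\partial D)$ and a *horizontal* part, on which $t$ is also a submersion.
- Every irreducible component of a fiber has non-empty boundary.

A *marking* is an oriented identification of a surface $G$ with a regular interior fiber. After an automorphism of $D$, we take this fiber to lie over $0$.

For example, let $t$ be a function with reduced zero divisor on a normal surface germ. A Milnor tube of $t$ is a fibration, which we call a *tube*. Smoothing the germ turns the tube into a fibration whose total space is the Milnor fiber.

Let $G_1,G_2$ be compact connected oriented surfaces with non-empty boundary. Index the boundary circles of $G_1$ by $i$ and those of $G_2$ by $j$. Suppose that we are given fibrations $(P_j,t)$ marked by $G_1$ and fibrations $(Q_i,s)$ marked by $G_2$.

**Definition 4.2.** A *splice* of these fibrations is a bifibered domain with two properties.

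1. The core is $G_1\times G_2$ with a product complex structure. On it, $s$ is a coordinate near each circle of $\partial G_1$, and $t$ is a coordinate near each circle of $\partial G_2$.
2. $R$ has one component $R_j$ for each $j$. Gluing $G_1\times\{|t|\le r\}$ to its inner boundary $G_1\times\{|t|=r\}$ gives the marked fibration $P_j$. Likewise, the components $S_i$ of $S$ give the $Q_i$.

For smooth fibrations, the Stein domain given by Proposition 3.2 is their *Stein splice*.

**Proposition 4.3.** *Splices exist. The Stein splice depends only on the deformation classes of the smooth marked fibrations. If $\partial G_1$ and $\partial G_2$ are connected, it is diffeomorphic to the manifold (1.1) formed from $P$ and $Q$.*

*Proof.* Make the following choices in order.

- Choose complex structures on $G_1,G_2$, with boundary coordinates $s,t$.
- Trivialize each fibration over a small disc around $0$, extending the marking. Remove these parts, and glue the remainders $R_j,S_i$ to $G_1\times G_2$.
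- Extend $s$ from the core to a fiberwise coordinate near the horizontal boundary of $R_j$, with $a=b$ on that boundary. Extend $t$ along $S_i$ in the same way.

Now glue the $i$-th horizontal face of $R_j$ to the $j$-th horizontal face of $S_i$ by matching $(s,t)$. The result is a splice, and every splice arises in this way.

Each choice ranges over a connected space. It can also be continued along any path of earlier choices and of fibrations. So Proposition 3.2(2) gives the second claim.

The last gluing identifies two copies of $T^2\times[0,1]$ in the boundary that share an end. This does not change the diffeomorphism type. Before it, we have the manifold (1.1), because a regular fiber is isotopic to a pushed-in fiber over $\partial D$. ∎

**Proposition 4.4.** *Let $W$ be a splice of tubes. Choose Stein fillings $V_{1,j},V_{2,i}$ of the canonical contact links of the corresponding germs.*

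1. *Replacing small balls around the base points by these fillings gives a Stein domain $V$ with the same contact boundary as $W$.*
2. *$V$ is homotopy equivalent to $G_1\times G_2$ with each $V_{1,j}$ attached along a copy of $G_1\times\{pt\}$ and each $V_{2,i}$ attached along a copy of $\{pt\}\times G_2$.*
3. *Suppose that, on each side, the marked and filled tubes are copies of a single one. If the fillings are simply connected with $c_1=0$, then so is $V$.*

*Proof.* Take $\rho$ as in the proof of Proposition 3.2, and a local embedding $z$ at a base point. Let $\kappa$ be a cut-off function equal to $1$ near $0$. For small $\epsilon'>0$, the function $\rho+\epsilon'\kappa\log|z|^2$ is strictly plurisubharmonic. Take its regularized maximum with $|z|^2-K$, for large $K$. This is a $J$-convex modification of $\rho$ that equals $|z|^2-K$ near $0$.

Remove a Milnor ball from that region, and attach the filling through a cylinder over the link. By Gray's theorem, we may parametrize the levels near both ends so that their complex tangencies are one fixed contact structure. Extend $J$ over the cylinder so that it preserves this oriented plane field. Shift the function of the filling down by a constant, and extend $\rho$ as an increasing function of the height. The levels in the cylinder are contact, so we obtain a Stein pair. This proves (1).

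Undoing the horizontal gluings does not change the homotopy type. In each base annulus, choose a disc that contains the image of the base point and meets the inner circle in an arc. The annulus retracts onto the union of this disc and that circle. The retraction lifts, and the filled part over the disc retracts onto the filling. This proves (2).

In (3), van Kampen's theorem gives $\pi_1(V)=1$, since the fillings kill both factors of $\pi_1(G_1\times G_2)$. Next, trivialize the determinant of the tangent bundle on the filled tube of side 1. With $dt$, this gives a trivialization of $TG_1$, the same for every $j$. Side 2 gives a trivialization of $TG_2$. Their product trivializes $\det T(G_1\times G_2)$ and agrees, up to homotopy, with the chosen trivializations along all attaching surfaces. Hence $c_1(V)=0$. ∎

## 5. Milnor fibers of splice type singularities

In this section we prove Theorem 1.1, with the notation of §2.2. We show that a Milnor fiber is a bifibered domain, and then deform its three parts separately.

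### 5.1. The smoothing

We have $w_{v_1}+w_{v_2}=(k\alpha,l\beta)$ for some positive integers $k,l$. Write $\sigma\cdot x$ and $\sigma\cdot y$ for the corresponding action of $\mathbb C^*$. Use the same notation for the actions on the targets that make $\varphi$ and $\psi$ equivariant. By (S2),
$$\sigma^{-1}\cdot\Phi(\sigma\cdot x,\sigma\cdot y)=\varphi(x)+O(\sigma),\qquad \sigma^{-1}\cdot\Psi(\sigma\cdot x,\sigma\cdot y)=\psi(y)+O(\sigma).\tag{5.1}$$
The error terms are holomorphic in $(x,y,\sigma)$ for bounded $(x,y)$ and small $\sigma$.

By (S3), $\psi$ is a chart of the hypersurface $\{t=1\}$ at $\zeta_j(1)$. Let $y_j(u)$, $|u|\le u_0$, be its inverse. Put $\zeta_j(t,u)=\sigma\cdot y_j(u)$, where $\sigma^l=t$. These points fill disjoint invariant neighborhoods of the punctured branches of $Z_2$.

Choose a continuous function $\nu_2(y)$, positive away from $0$, with $\nu_2(\sigma\cdot y)=|\sigma|\nu_2(y)$ and with $\nu_2=|t|^{1/l}$ on these neighborhoods. Define $\nu_1(x)$ symmetrically, and put $\nu=\max(\nu_1,\nu_2)$.

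We choose three constants, in this order: a small generic value $c=(c_1,c_2)$, a small $\sigma_0>0$, and a small $\delta>0$. *Generic* means two things:

- $c_1$ and $c_2$ are regular values of $\varphi$ and $\psi$;
- for all small $\delta>0$, the values $\delta\cdot c$, $\delta\cdot c_1$ and $\delta\cdot c_2$ avoid the discriminants of $X$, the $X_{1,j}$ and the $X_{2,i}$ respectively.

The second condition holds when the initial forms of the discriminants do not vanish at $c$. Put
$$W=\{\Phi=\delta\cdot c_1,\ \Psi=\delta\cdot c_2,\ \nu\le\sigma_0\},$$
$$F_{1,j}=\{(x,t):\Phi(x,\zeta_j(t))=\delta\cdot c_1,\ \nu_1(x)\le\sigma_0,\ |t|\le\sigma_0^l\},$$
and define $F_{2,i}$ symmetrically.

By (5.1), $(s,t)$ are local coordinates on the part of $F_{1,j}$ where $\nu_1\ge\max(\delta,|t|^{1/l})$. This part consists of boundary collars of the fibers of $t$. The same holds for $\delta=0$, away from the origin. Together with Lemma 5.2 below, this shows that $F_{1,j}$ is a smoothed tube of $(X_{1,j},t)$. So it is the Milnor fiber of $X_{1,j}$. Its fiber over $t=0$ does not depend on $j$.

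**Theorem 5.1.** *The Milnor fiber of $X$ is Stein deformation equivalent to the Stein splice of the fibrations $(F_{1,j},t)$ and $(F_{2,i},s)$, marked on each side by their common zero fiber.*

### 5.2. The bifibered structure

Decompose $W$ into
$$C=\{\nu\le\delta\},\qquad R=\{\nu=\nu_2\ge\delta\},\qquad S=\{\nu=\nu_1\ge\delta\}.$$
Rescale a point of $R$ by $\nu^{-1}$. By (5.1), $\psi$ is small at the rescaled point. So $y=\zeta_j(t,u)$ for some $j$, and $R$ splits into parts $R_j$.

Write $t=\sigma^l$ and $x=\sigma\cdot x'$. On $R_j$, the equations $\Psi=\delta\cdot c_2$ become $u+O(\sigma)=(\delta/\sigma)\cdot c_2$. By the implicit function theorem, they have a unique solution
$$u=U\big(x',\sigma,(\delta/\sigma)\cdot c_2\big),\qquad U(x',\sigma,v)=v+O(\sigma).$$
Here $U$ is holomorphic and $|u|<u_0/2$. By uniqueness, $u$ depends only on $(x,t)$.

For complex $\tau$ with $|\tau|\le2$, put
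$$R_j^\tau=\big\{(x,t):\ \Phi\big(x,\zeta_j(t,\tau u)\big)=\delta\cdot c_1,\quad \delta^l\le|t|\le\sigma_0^l,\quad \nu_1(x)\le|t|^{1/l}\big\}.$$
Then $R_j^1\cong R_j$ and $R_j^0\subset F_{1,j}$.

**Lemma 5.2.** *The equations of $R_j^\tau$ have maximal rank with respect to $x$ at all points where*
$$\nu_1(x)=|t|^{1/l},\qquad\text{or}\qquad |t|=\delta^l,\qquad\text{or}\qquad |t|\ge(\sigma_0/4)^l .$$
*At points of the first kind, $s$ is a local coordinate on the fiber. For $\delta=0$, the rank is maximal wherever $t\ne0$.*

*Proof.* The rescaled equations are $\varphi(x')+O(\sigma)=(\delta/\sigma)\cdot c_1$. At points of the first kind they are close to those of $Z_1$ along $\{\nu_1=1\}$, so (S3) applies. At points of the second kind, the error is $O(\delta)$ and the right side runs over a compact set of regular values of $\varphi$.

For small $\delta$, points of the third kind are covered by compactness and the last assertion. It remains to prove that assertion.

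Suppose that it fails for arbitrarily small $\sigma_0$. The curve selection lemma gives an analytic arc $(x',\sigma,\tau)(\epsilon)$ of solutions at which the rank drops, with $\sigma(0)=0$ and $\sigma\not\equiv0$. Apply Lemma 2.2 to the arc $(x,t)(\epsilon)$ and to the splice type system $f=\Phi(x,\zeta_j(t))$. We obtain $\omega$ and $z^0$.

Let $N_{v,i}$ be the $\omega$-weight of $f_{v,i}$. By (S2) and the proof of Proposition 2.1, every monomial of $\Phi_{v,i}$ has $\omega$-weight at least $N_{v,i}$ after the substitution $y=\zeta_j(t)$.

Since $\delta=0$, both $u$ and $x_\lambda\partial_\lambda u=x'_\lambda\,\partial U/\partial x'_\lambda$ are $O(\sigma)$. So replacing $\zeta_j(t)$ by $\zeta_j(t,\tau u)$ multiplies each $y_\mu$ by a factor that tends to $1$. The logarithmic derivatives of these factors with respect to $x$ tend to $0$. Writing $\tilde f=\Phi(x,\zeta_j(t,\tau u))$, we get along the arc
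$$\epsilon^{-N_{v,i}}\tilde f_{v,i}\to\operatorname{in}_\omega f_{v,i}(z^0),\qquad \epsilon^{-N_{v,i}}x_\lambda\partial_\lambda\tilde f_{v,i}\to(x_\lambda\partial_\lambda\operatorname{in}_\omega f_{v,i})(z^0).$$
The first limit is zero. By Lemma 2.2, with the column of $t$ deleted, the second limit has maximal rank. This contradicts the choice of the arc. ∎

**Lemma 5.3.** *$W=C\cup R\cup S$ is a bifibered domain, and its Stein domain is the Milnor fiber of $X$.*

*Proof.* Take
$$a=\frac{\log(|s|^{1/k}/\delta)}{\log(\sigma_0/\delta)},\qquad b=\frac{\log(|t|^{1/l}/\delta)}{\log(\sigma_0/\delta)}.$$
Consider the region where $\nu\ge\delta/2$ and $1/2\le\nu_1/\nu_2\le2$. By (5.1), $W$ is there a graph over $(s,t)$ for each pair of branches $(i,j)$. This gives the charts.

By Lemma 5.2, the critical points of $t$ on $R$ form a compact analytic set in the interior. This set is finite, and no fiber has a closed component, because $W\subset\mathbb C^n$. The same holds on $S$. Thus $W$ is bifibered. Its complex structure is admissible, and we may take $g=|z|^2$.

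Choose the data of Proposition 3.2 so that $M$ is an increasing affine function of $M'$, a fixed smoothing of $\max(\log\nu_1,\log\nu_2)$. Arrange that $h=1$ where $M'=\log(\sigma_0/2)$.

Since $g$ is convex everywhere, we can change $\chi$ by linear interpolation to any convex non-decreasing function with $\chi(0)=0$ and $\chi(\theta)=1$ that vanishes on the negative axis. So we may assume that $h$ is a function of $M'$, independent of $\delta$ and supported in $\{\nu\ge\sigma_0/4\}$.

The differential of $\rho=h+\epsilon|z|^2$ is a non-trivial non-negative combination of $d|z|^2$, $d|s|^2$ and $d|t|^2$. No such combination vanishes on $X\smallsetminus\{0\}$ where the functions involved are small and non-zero. Otherwise, curve selection in their graph would give an arc of such points along which all of them increase; compare [M, Corollary 3.4].

So for small $\sigma_0$, the function $\rho$ has no critical point on $X\cap\{0<\rho\le1\}$. Fix $\epsilon$, and a level $\rho_0$ that bounds a round Milnor ball. For small $\delta$, $\rho$ has no critical point on $W\cap\{\rho_0\le\rho\le1\}$. Its sublevel sets give the required deformation. ∎

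### 5.3. Proof of Theorem 5.1

Put $G_1=\{\varphi=c_1,\ \nu_1\le1\}$ and $G_2=\{\psi=c_2,\ \nu_2\le1\}$. These are the Milnor fibers of the reduced curves $Z_1$ and $Z_2$. They are connected, and their boundary circles correspond to the branches.

**The core.** By (5.1), the rescaled cores $\delta^{-1}\cdot C$ form a smooth family whose member at $\delta=0$ is $G_1\times G_2$. Trivialize this family, preserving the rescaled $s$ and $t$ near the faces. This deforms the complex structure of $C$ to a product structure. Throughout the deformation, $s$ and $t$ stay holomorphic and the rescaled $|z|^2$ is convex.

Thus $W$ deforms to a splice of fibrations $P_j=R_j\cup(G_1\times\text{disc})$ and $Q_i=S_i\cup(\text{disc}\times G_2)$. It remains to deform $P_j$ to $F_{1,j}$, the other side being symmetric.

**The sides.** By Lemma 5.2, the critical points of $t$ on the $R_j^\tau$ stay away from the boundary. Hence the singular points of these surfaces form an analytic set that is proper over $\{|\tau|<2\}$. Its image is analytic and contains neither $0$ nor $1$, so it is discrete. Choose a path from $1$ to $0$ that avoids it.

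After rescaling, the inner boundaries $R_j^\tau\cap\{|t|=\delta^l\}$ form a smooth family of bundles over the circle, with parameters $(\tau,\delta)$. At $\delta=0$, each of them is $G_1\times S^1$. Trivialize this family starting from $\delta=0$.

Two other trivializations are prescribed. At $\tau=1$ we have the one coming from the core. At $\tau=0$ we have the one coming from $F_{1,j}\cap\{\nu_1\le\delta,\ |t|\le\delta^l\}$, whose rescaled limit is $G_1\times\text{disc}$. Both tend to the identity as $\delta\to0$. They are therefore homotopic to ours, and we adjust ours to agree with them at the ends of the path.

Capping the $R_j^\tau$ with $G_1\times\text{disc}$ now gives a deformation of smooth marked fibrations. It starts at $P_j$. It ends at $F_{1,j}$ with boundary collars of the fibers removed, which is isomorphic to $F_{1,j}$. The resulting markings of the common zero fiber all tend to the identity as $\delta\to0$, so they are isotopic.

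Lemma 5.3 and Propositions 3.2 and 4.3 complete the proof. ∎

**Corollary 5.4.** *The Milnor fiber of $X$ is obtained by Proposition 4.4 from a splice of tubes of the side singularities, filled with their Milnor fibers.*

*Proof.* Move the marked fiber of each $F_{1,j}$ through regular values to $t=(\sigma_0/2)^l$, and do the same on side 2. This does not change the Stein splice. By Lemma 5.2, the new marked fibers stay regular as $\delta$ decreases to $0$.

We obtain splices $W^\delta$, all deformation equivalent for $\delta>0$, with $W^0$ a splice of tubes. They form a smooth family away from the base points, and are the given smoothings near those points. The choices $J,h,g$ for $W^0$ extend to small $\delta$, because convexity is an open condition. So does the modification of $\rho$ made in Proposition 4.4.

The modified and unmodified functions are $J$-convex and agree near the boundary. Hence they give the same Stein class. The modified one cuts out the Milnor fibers of the sides in round balls. ∎

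**Example 5.5.** Consider the system
$$z_1^2+z_2^3+z_3z_4=z_3^5+z_4^2+z_1z_2^4=0$$
from [NW4, CPS1]. Its sides are the Brieskorn singularities with exponents $(2,3,7)$ and $(2,5,11)$. Their Milnor numbers are $12$ and $40$, and $G_1,G_2$ have genera $1$ and $2$. The Milnor fiber is their Stein splice, with $b_2=12+40+2\cdot4=60$. ⋄

## 6. Beyond the semigroup condition

In this section we prove Theorem 1.2. The induction requires a slightly more general statement.

Let $X$ have rational homology sphere link $\Sigma$. Choose finitely many distinct irreducible curve germs on $X$, with links $K_1,K_2,\dots$, and give them integer weights $k_1,k_2,\dots\ge1$. Let $A$ be the quotient of $H_1(\Sigma\smallsetminus\bigcup K_q)$ by the $k_q$-th multiples of the meridians. This finite group defines a normal branched cover $\widetilde X\to X$. With no curves, it is the universal abelian cover.

**Theorem 6.1.** *The canonical contact link of $\widetilde X$ has a simply connected Stein filling with $c_1=0$.*

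*Proof.* Take a good resolution of $X$ and the curves. Its graph is a tree of rational curves $E_v$, with arrows for the chosen germs. The graph and the weights determine the oriented link of $\widetilde X$, hence its contact structure [CNP]. So we may change the analytic structure.

We argue by induction on the number of nodes, that is, vertices of valency at least three, counting arrows. If there is at most one node, $\Sigma$ is a Seifert orbifold. The link of $\widetilde X$ is then that of a Brieskorn complete intersection, possibly smooth. This is Neumann's theorem [N]; see [P, §6] for orbifolds. Its Milnor fiber is the required filling.

Otherwise, choose an intersection point $p=E'\cap E''$ of two exceptional curves with nodes on both sides. Say that $E'$ is on side 1 and $E''$ is on side 2.

**Step 1: an analytic model.** By negative definiteness, there are rational divisors $B_1,B_2$, with positive coefficients and supported on sides 1 and 2, such that
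$$(B_1+E'')\cdot E_v=0\ \text{ on side 1},\qquad (B_2+E')\cdot E_v=0\ \text{ on side 2}.$$
Let $m$ be the coefficient of $E'$ in $B_1$, and $n$ that of $E''$ in $B_2$. Then $B_1^2=-m$, $B_2^2=-n$ and $B_1\cdot B_2=mn$. Negative definiteness gives $mn<1$.

We plumb side 1 so that a multiple $\sum m_vE_v$ of $B_1+E''$ is principal, as in [NP]. For $v$ on side 1, the sum of the $m_{v'}$ over its neighbors is $-m_vE_v^2$. So the line bundle of degree $E_v^2$ on $\mathbb P^1$ carries a function that vanishes to order $m_v$ on the zero section and to order $m_{v'}$ on one fiber for each neighbor. At the crossings these functions are monomials in suitable coordinates, and we plumb by identifying those coordinates.

Taking a root gives a multivalued function $t_0$ near side 1, with divisor $B_1+E''$. In the same way we get $s_0$ near side 2, with divisor $B_2+E'$. Plumb the two sides at $p$, along a unit bidisc in which
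$$t_0=u^mv,\qquad s_0=uv^n .$$
Add transversal discs for the arrows. Contracting the compact curves gives our model of $X$.

For small $\epsilon$, impose $|t_0|\le\epsilon^{m+1}$ and $|s_0|\le\epsilon^{1+n}$ wherever these functions are defined. Since $mn<1$, the first inequality implies the second on $|v|=1$, and the second implies the first on $|u|=1$. So they define a plumbing neighborhood $N_\epsilon$ of the exceptional curve.

Its boundary is $\Sigma=M_1\cup M_2$, with $|t_0|$ constant on $M_1$ and $|s_0|$ constant on $M_2$. The two parts meet along the torus $T=\{|u|=|v|=\epsilon\}$.

**Step 2: the cover.** Define $A_1,A_2$ from $M_1,M_2$ in the way that $A$ was defined from $\Sigma$. Both groups have rank one. The kernel of $H_1(T)\to A_k$ is infinite cyclic; let $l_k$ be a generator.

The winding number of $t_0$ vanishes on $l_1$, and that of $s_0$ vanishes on $l_2$. Choose the signs of $l_1,l_2$, and positive powers $t,s$ of $t_0,s_0$, so that $t$ winds once along $l_2$ and $s$ winds once along $l_1$.

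By Mayer–Vietoris, $A=(A_1\oplus A_2)/H_1(T)$. It follows that
$$\ker(A_1\to A)=\langle l_2\rangle,\qquad \ker(A_2\to A)=\langle l_1\rangle,\qquad \ker(H_1(T)\to A)=\mathbb Zl_1\oplus\mathbb Zl_2 .$$
So $t$ is single-valued on each component of the preimage of $M_1$, and $s$ on each component of the preimage of $M_2$. On each torus over $T$, the map $(\arg s,\arg t)$ is a diffeomorphism onto $S^1\times S^1$.

Put $I_k=\operatorname{coker}(H_1(T)\to A_k)$. The components over $M_1$, $M_2$ and $T$ are indexed by $I_2$, $I_1$ and $I_1\times I_2$ respectively. Thus each component $\widetilde M_{1,j}$ meets each component $\widetilde M_{2,i}$ in exactly one torus.

Deck transformations coming from $A_2$ permute the $\widetilde M_{1,j}$ transitively and preserve the index $i$. We use them to identify these components with one another, and choose the branches of $t$ accordingly. We do the same on side 2.

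The functions $s,t$ are submersions near the link, also at branch points, since the branch curves are transverse to their fibers. So the part of $\widetilde X$ between the preimages of $\partial N_{\epsilon/2}$ and $\partial N_\epsilon$ is a collar.

Its contact structure is the canonical one. Indeed, use the given complex structure and $g=|z|^2$, for an embedding $z$ of $\widetilde X$. Apply the curve selection argument of Lemma 5.3 at the points of the exceptional curve, in the cover of the resolution. For small $\epsilon$, it shows that the function $\rho$ has no critical point other than the singular point. Gray's theorem then identifies its outer level with a small round link.

**Step 3: the side singularities.** Consider the smooth toric surface whose fan consists of the quadrant of $(u,v)$ and a regular subdivision of the cone spanned by $(0,1)$ and $(-n,1)$. Replace side 2 by a neighborhood of its compact curves. Let $D_0$ be the curve of the last ray.

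Along $D_0$, the order of $s_0$ is zero, and that of $t_0$ is a positive multiple of $1-mn$. So $t_0$ extends, and vanishes exactly on the compact curves and $D_0$. The compact curves are therefore negative definite. They contract to a singularity $X_1$ with rational homology sphere link.

The class $l_2$ is a positive multiple of the meridian of $D_0$. Give $D_0$ this multiple as its weight, and keep the weighted arrows of side 1. The new graph has fewer nodes, and its group is $A_1/\langle l_2\rangle$.

In the cover $\widetilde X_1$, the preimage of $M_1$ is therefore one copy of $\widetilde M_{1,j}$. The function $t$ is single-valued and holomorphic on $\widetilde X_1$. Its zero divisor is reduced, because the meridians upstairs have class $l_2$.

The inequalities of Step 1 define a tube $(P,t)$ of $\widetilde X_1$ whose part over the boundary circle is $\widetilde M_{1,j}$. Its horizontal boundary is trivialized by $\arg s$. Its regular fiber $G_1$ is connected, since $\widetilde M_{1,j}$ is connected and $t$ winds once along $l_2$. The circles of $\partial G_1$ are indexed by $I_1$. Symmetrically, we obtain $\widetilde X_2$ and a tube $(Q,s)$.

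**Step 4: splicing.** Splice $|I_2|$ copies of $P$ with $|I_1|$ copies of $Q$, with identical markings on each side. The outer boundary consists of the $\widetilde M_{1,j}$ and the $\widetilde M_{2,i}$, glued along one torus for each pair $(i,j)$ by matching $(\arg s,\arg t)$.

By Step 2 this is the link of $\widetilde X$ with its two fibrations, up to constant rotations of the tori. Such rotations can be undone by a deformation. By Proposition 3.2(3), the contact boundary of the splice is the canonical contact link of $\widetilde X$.

By induction, the links of $\widetilde X_1$ and $\widetilde X_2$ have simply connected Stein fillings $V_1,V_2$ with $c_1=0$. Proposition 4.4 gives the required filling $V$. ∎

*Proof of Theorem 1.2.* Part (1) is Theorem 6.1 with no curves. For (2), follow the same induction with $A=0$.

In this case $l_1,l_2$ form a basis of $H_1(T)$, and all weights remain equal to one. The links $\Sigma_1,\Sigma_2$ of $X_1,X_2$ are integral homology spheres, and $\Sigma$ is their splice. Let $g_1,g_2$ be the genera of $G_1,G_2$, each of which has one boundary circle. Proposition 4.4(2) and Mayer–Vietoris give
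$$H_2(V)=H_2(V_1)\oplus H_2(V_2)\oplus\big(H_1(G_1)\otimes H_1(G_2)\big).\tag{6.1}$$
The summands are carried by pieces with disjoint interiors, so they are orthogonal. The last one is a sum of $2g_1g_2$ hyperbolic planes. Hence $\operatorname{sign}V=\operatorname{sign}V_1+\operatorname{sign}V_2$.

The Casson invariant is also additive under splicing [BN]. For Brieskorn complete intersections, the equality $\operatorname{sign}=8\lambda$ is proved in [FS, NW1]. The result follows. ∎

*Proof of Corollary 1.3.* The minimal resolution always deforms to a negative definite Stein filling [BO]. So it suffices to show that $b_2^+(V)=0$ forces $\Sigma$ to be $S^3$ or the Poincaré sphere.

In the base case, $V$ is a Milnor fiber and $b_2^+(V)=2p_g$. The singularity is then smooth or a rational double point, and the claim follows.

In the inductive step, (6.1) gives $b_2^+(V_1)=b_2^+(V_2)=0$ and $g_1g_2=0$. Say $g_1=0$. Then $M_1$ is a solid torus with meridian $l_1$, so $\Sigma\cong\Sigma_2$, and induction applies. ∎

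Both exceptions do have a unique Stein filling [CE, OO].

**Example 6.2.** Take the two-node diagram with leaf weights $2,3$ at each node and weights $1,37$ on the internal edge. It fails the semigroup condition, and Wahl asks in [W] whether its link belongs to a complete intersection.

The sides are $S^3$ and $\Sigma(2,3,37)$, with $g_1=g_2=1$. By (6.1), the canonical contact structure has a simply connected Stein filling with $c_1=0$, $b_2=76$ and signature $-48$. So the absence of a filling with these Milnor fiber properties cannot be used to answer the question negatively. ⋄
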